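\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Amp}{\operatorname{Amp}}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\Pic}{\operatorname{Pic}}
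\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{The Cone Conjecture for Calabi--Yau Surface Pairs in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Morrison--Kawamata--Totaro cone conjecture for klt Calabi--Yau pairs of dimension two over any algebraically closed field of positive characteristic.
The central step is a uniform height bound, over a function field, for the polarizations of a fixed surface with a given Hilbert polynomial.
It is obtained from the trace map of Frobenius, and it produces the required automorphisms through the Northcott property.
The characteristic may divide the index of the pair, and the proof uses neither a Torelli theorem nor a lifting to characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

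Let $k$ be an algebraically closed field of characteristic $p>0$.
Let $X$ be a normal projective surface over $k$, and let $\Delta$ be an effective $\R$-divisor on $X$.
We call $(X,\Delta)$ a \emph{klt Calabi--Yau pair} if it is Kawamata log terminal and $K_X+\Delta$ is numerically trivial.
Write $\Aut(X,\Delta)$ for the group of automorphisms of $X$ preserving $\Delta$, and $N^1(X)$ for the lattice of Cartier divisors modulo numerical equivalence.
The space $N^1(X)_\R$ contains the ample cone $\Amp(X)$, its closure $\Nef(X)$, and the cone $\Eff(X)$ generated by effective divisors.
Put
\[
\Nef^e(X):=\Nef(X)\cap\Eff(X).
\]
The cone conjecture of Morrison \cite{Mor93}, Kawamata \cite{Kaw97} and Totaro \cite{Tot10} predicts that $\Aut(X,\Delta)$ acts on $\Nef^e(X)$ with a rational polyhedral fundamental domain.
On a surface, the version for the movable cone is the same statement.

Over $\mathbb C$, the case of smooth surfaces with $\Delta=0$ is due to Sterk and Looijenga \cite{Ste85}, Namikawa \cite{Nam85} and Kawamata \cite{Kaw97}.
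In \cite{Tot10}, Totaro proved the conjecture for all complex klt Calabi--Yau pairs of dimension two.
In positive characteristic, it was proved for abelian varieties by Prendergast-Smith \cite{Pre12}, for K3 surfaces with $p$ odd by Lieblich and Maulik \cite{LM18}, and for Enriques surfaces with $p$ odd by Wang \cite{Wan19}.
In \cite{BMS26}, Brandhorst, Martin and Schnieders treated Enriques surfaces in every characteristic.

Our main result is the conjecture for all klt Calabi--Yau surface pairs over $k$.

\begin{theorem}[Cone conjecture]\label{thm:cone}
Let $(X,\Delta)$ be a klt Calabi--Yau pair of dimension two over $k$.
There is a rational polyhedral cone $\Pi\subset\Nef^e(X)$ with the following properties.
\begin{enumerate}
\item The cone $\Nef^e(X)$ is the union of the cones $g_*\Pi$ for $g\in\Aut(X,\Delta)$.
\item The interiors of $\Pi$ and $g_*\Pi$ are disjoint unless $g$ acts trivially on $N^1(X)$.
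\end{enumerate}
\end{theorem}

The difficulty is to construct enough automorphisms.
It is concentrated in the case where $X$ is smooth and the components of $\Delta$ have negative definite intersection matrix.
Over $\mathbb C$, Totaro contracts $\Delta$, passes to the index-one cover, and uses the Torelli theorem when this cover is birational to a K3 surface.
If $p$ divides the index, the cover is inseparable and this argument is not available.
We observe that in this case $\Delta$ has simple normal crossings support, and we use the following statement in place of the Torelli theorem.

\begin{theorem}[Orbits of polarizations]\label{thm:orbits}
Let $(X,\Delta)$ be a klt Calabi--Yau surface pair over $k$.
Assume that $X$ is smooth and that $\Delta$ is a $\Q$-divisor with simple normal crossings support.
Then the ample classes $L\in N^1(X)$ with given values of $L^2$ and $K_X\cdot L$ form finitely many $\Aut(X)$-orbits.
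\end{theorem}

If $X$ descends to a finite field, this follows from the finiteness of the set of rational points of a Hilbert scheme.
In general $X$ only descends to a finitely generated field, and we have to bound the height of the moduli point of $(X,L)$ independently of $L$.
We spread $X$ out over a curve and compare two thresholds: the twist needed for the multiples of $L$ to acquire one section, and the twist needed for them to acquire a spanning set of sections.
Since $K_X+\Delta$ is torsion, the trace of Frobenius can be used to pass from high multiples of $L$ to a fixed multiple.
This forces the two thresholds to lie within a bounded distance of each other, and the height bound follows.

The passage from Theorem~\ref{thm:orbits} to Theorem~\ref{thm:cone} uses reduction theory for hyperbolic lattices.
As usual, the cone conjecture has the following consequences.

\begin{corollary}\label{cor:finite}
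Let $(X,\Delta)$ be a klt Calabi--Yau surface pair over $k$.
Up to the action of $\Aut(X,\Delta)$, the surface $X$ has finitely many contractions and finitely many irreducible curves of negative self-intersection.
The image of $\Aut(X,\Delta)$ in $\operatorname{GL}(N^1(X))$ is finitely presented.
\end{corollary}

The results of \cite{Pre12,LM18,Wan19,BMS26} concern smooth varieties with $\Delta=0$.
To our knowledge, the conjecture for klt pairs was open in positive characteristic, already for rational surfaces with klt singularities and numerically trivial canonical class.
Theorem~\ref{thm:cone} covers these surfaces, and its proof treats K3 and Enriques surfaces by the same argument, including for $p=2$.
Over $\mathbb C$, an analogue of Theorem~\ref{thm:orbits} for smooth varieties of any dimension with torsion canonical class was proved by Serebrennikov \cite{Ser26}.

Several of our tools are adapted from earlier work.
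Bounding direct images by means of a divisor with controlled singularities goes back to Viehweg and Esnault--Viehweg \cite{EV90}; see also \cite{PS14} for the use of an inequality that improves its own threshold.
The replacement of vanishing theorems by Frobenius traces and Castelnuovo--Mumford regularity follows Keeler \cite{Kee08}, Schwede \cite{Sch14} and Patakfalvi \cite{Pat14}.
The division into three cases in Section~\ref{sec:covers}, the use of Mordell--Weil translations, and the sorting of curves by their intersections with $\Delta$ follow Totaro \cite{Tot10}.

Section~\ref{sec:pairs} collects the results on surfaces and convex cones that we quote.
In Section~\ref{sec:heights}, we prove the height bound and Theorem~\ref{thm:orbits}.
In Section~\ref{sec:covers}, we cover the ample cone of a smooth surface by translates of one polyhedral cone.
Section~\ref{sec:cone} contains the proofs of Theorem~\ref{thm:cone} and Corollary~\ref{cor:finite}.

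\section{Calabi--Yau pairs and convex cones}\label{sec:pairs}

A \emph{curve} on a surface is reduced and irreducible, and it is \emph{negative} if its self-intersection is negative.
A \emph{contraction} is a morphism $f\colon X\to Z$ to a projective variety with $f_*\cO_X=\cO_Z$.
We use the following facts about a projective klt surface pair $(X,\Delta)$ over $k$, where $\Delta$ is an effective $\Q$-divisor.

\begin{enumerate}
\item[(F1)] The surface $X$ is $\Q$-factorial \cite[Propositions~2.28 and~10.9]{Kol13}.
\item[(F2)] If $K_X+\Delta$ is nef, then it is semiample \cite{Tan14}. In particular, $K_X+\Delta\equiv0$ implies $K_X+\Delta\sim_\Q0$.
\item[(F3)] If $K_X+\Delta\equiv0$, then every nef Cartier divisor on $X$ is numerically equivalent to a semiample $\Q$-divisor \cite{BS23}.
\item[(F4)] Only finitely many exceptional divisors over $X$ have discrepancy at most $0$ \cite[Proposition~2.36]{KM98}. The proof requires only a log resolution.
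\item[(F5)] If $X$ is smooth, every $K_X$-negative extremal ray of $\NE(X)$ is spanned by a curve $C$ with $-K_X\cdot C\le3$ \cite[Theorem~1.24]{KM98}.
\end{enumerate}

If $(X,\Delta)$ is a klt Calabi--Yau pair with real coefficients, there is one with rational coefficients and the same support.
Indeed, the condition $K_X+\Delta\equiv0$ is a system of rational linear equations in the coefficients, and the klt condition is open.
Thus (F3) also applies to such a pair.

Let $\Lambda$ be a free abelian group of finite rank, and let $\mathcal C\subset\Lambda_\R$ be an open convex cone whose closure contains no line.
Write $\mathcal C^+$ for the convex hull of $\overline{\mathcal C}\cap\Lambda_\Q$.
Let $G\subset\operatorname{GL}(\Lambda)$ be a subgroup preserving $\mathcal C$.
A \emph{polyhedral cover} for $G$ is a rational polyhedral cone $\Sigma\subset\overline{\mathcal C}$ with $\mathcal C\subset G\cdot\Sigma$.

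\begin{theorem}[{Looijenga \cite[Proposition~4.1, Application~4.14 and Corollary~4.15]{Loo14}}]\label{thm:looijenga}
Suppose that $G$ has a polyhedral cover.
Then $G$ acts on $\mathcal C^+$ with a rational polyhedral fundamental domain, and $G$ is finitely presented.
\end{theorem}

For a group of automorphisms of $X$, we apply this terminology to its image in $\operatorname{GL}(N^1(X))$ and to $\mathcal C=\Amp(X)$.

\begin{lemma}\label{lem:plus}
For a klt Calabi--Yau surface pair $(X,\Delta)$, we have $\Nef^e(X)=\Amp(X)^+$.
\end{lemma}

\begin{proof}
By (F3), every rational nef class is effective, so $\Amp(X)^+\subset\Nef^e(X)$.
Conversely, let $x=\sum a_iC_i$ be nef, where the $C_i$ are curves and $a_i>0$.
Consider the classes $y=\sum b_iC_i$ with $b_i\ge0$ and $y\cdot C_i\ge0$ for all $i$.
They form a rational polyhedral cone of nef classes containing $x$.
Hence $x\in\Amp(X)^+$.
\end{proof}

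\section{Frobenius traces and heights}\label{sec:heights}

This section proves Theorem~\ref{thm:orbits}.
We first work over the function field of a curve and then pass to finitely generated fields.

\subsection{Heights and Hilbert points}\label{subsec:hilbert}
Let $\kappa$ be an algebraically closed field of characteristic $p$, let $B$ be a smooth projective connected curve over $\kappa$, and put $\cK=\kappa(B)$.
The \emph{height} $h(x)$ of $x\in\PP^n(\cK)$ is the degree of the pullback of $\cO(1)$ under the corresponding morphism $B\to\PP^n$.
If $x$ has homogeneous coordinates that are global sections of a line bundle $\mathcal M$ on $B$, then $h(x)\le\deg\mathcal M$.
For $z\in\cK$, put $h(z)=h([1:z])$.

By Gotzmann's theorem \cite{Got78}, to a Hilbert polynomial $Q$ one can attach an integer $M(Q)\ge1$ with the following property.
The ideal sheaf of every closed subscheme $Y$ of a projective space with Hilbert polynomial $Q$ is $M(Q)$-regular.
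In particular, the forms of degree $M(Q)$ surject onto $H^0(Y,\cO_Y(M(Q)))$, and this space has dimension $Q(M(Q))$.

Fix the Hilbert polynomial $P$ of a surface with a very ample divisor, and set
\[
M=M(P(4t)),\qquad N=4M,\qquad M'=M(P(Nt)).
\]
Let $\cH$ be the Hilbert scheme over $\F_p$ of subschemes of $\PP^{P(N)-1}$ with Hilbert polynomial $P(Nt)$.
We embed $\cH$ in a projective space by the Pl\"ucker coordinates in degree $M'$.
If $L$ is a very ample divisor with Hilbert polynomial $P$ on a surface $X$, then $h^0(X,NL)=P(N)$.
Thus a basis of $H^0(X,NL)$ defines a point of $\cH$, called a \emph{Hilbert point} of $(X,L)$.
Different bases give points in the same $\operatorname{PGL}_{P(N)}$-orbit.

\subsection{The trace of Frobenius}\label{subsec:trace}
In this subsection and the next, $X$ is a smooth projective geometrically connected surface over $\cK$.
We assume given an effective $\Q$-divisor $\Delta$ on $X$ whose pullback to $X_{\overline\cK}$ has simple normal crossings support and coefficients at most $\delta$, where $0\le\delta<1$.
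We also fix $m\ge1$ such that $m\Delta$ is integral and $m(K_X+\Delta)\sim0$.

Choose a normal projective threefold $\cX$ over $\kappa$ and a morphism $f\colon\cX\to B$ with generic fiber $X$.
Fix a canonical Weil divisor $K_\cX$, and take its restriction to $X$ as $K_X$.
Sections of divisors are regarded as rational functions.
Fix $b\in B(\kappa)$ and put $F=f^*b$.
Since $B-\{b\}$ is affine, we have the following property.
\begin{itemize}
\item[$(*)$] If $D$ is a Weil divisor on $\cX$ and $s\in H^0(X,D|_X)$, then $\lambda s\in H^0(\cX,D+aF)$ for some $\lambda\in\cK^\times$ and all large $a$.
\end{itemize}

Let $q=p^e$, and let $\Fr^e$ be the $e$-th iterate of the absolute Frobenius.
On the smooth locus of $\cX$, duality for $\Fr^e$ gives the trace map
\[
T\colon\Fr^e_*\cO((1-q)K_\cX)\longrightarrow\cO.
\]
Locally on this locus, every $\cO$-linear map $\Fr^e_*\cO\to\cO$ has the form $z\mapsto T(wz)$ for a section $w$ of $\cO((1-q)K_\cX)$.
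We view $T$ as an additive map on rational functions satisfying $T(y^qz)=yT(z)$.
As $\cX$ is normal, for every Weil divisor $D$ we have
\begin{equation}\label{eq:trace}
T\bigl(H^0(\cX,(1-q)K_\cX+qD)\bigr)\subset H^0(\cX,D).
\end{equation}

The next lemma is an instance of Fedder's criterion \cite{Fed83}.

\begin{lemma}\label{lem:fedder}
Let $L$ be a very ample divisor on $X$, and put $\varepsilon=(1-\delta)/(2L^2)$.
Let $Z_1\le q\Delta$ be an effective integral divisor, and let $Z_2\in|nL|$ with $0\le n\le\varepsilon q$.
Then
\[
T\colon\Fr^e_*\cO_X((1-q)K_X-Z_1-Z_2)\longrightarrow\cO_X
\]
is surjective.
\end{lemma}

\begin{proof}
Let $x$ be a closed point of $X$, and let $\bar x$ be a point of $X_{\overline\cK}$ above it.
Choose formal coordinates $x_1,x_2$ at $\bar x$ in which $Z_1$ has equation $x_1^{b_1}x_2^{b_2}$, with $b_1,b_2\le\delta q$.
Intersecting with a general member of $|L|$ through $\bar x$ shows that the multiplicity of $Z_2$ at $\bar x$ is at most $nL^2\le(1-\delta)q/2$.
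Hence a local equation $z\in\cO_{X,x}$ of $Z_1+Z_2$ contains a monomial in which both exponents are less than $q$.
So $z\notin(x_1^q,x_2^q)$, and therefore $z$ is not in the ideal generated by the $q$-th powers of the elements of $\mathfrak m_x$.

The $\cO_{X,x}$-module $\Fr^e_*\cO_{X,x}$ is finite free, and we have shown that $z$ is part of a basis.
Thus some linear map $\Fr^e_*\cO_{X,x}\to\cO_{X,x}$ sends $z$ to $1$.
This means that $T(wz)=1$ for a local section $w$ of $\cO_X((1-q)K_X)$.
\end{proof}

\subsection{The height bound}

\begin{proposition}[Bounded height]\label{prop:height}
There is a constant $C$ such that, for every very ample divisor $L$ on $X$ with Hilbert polynomial $P$, some Hilbert point of $(X,L)$ in $\cH(\cK)$ has height at most $C$.
\end{proposition}

\begin{proof}
We begin with two choices that do not involve $L$.
By $(*)$, there are an integer $c_1\ge0$ and a section
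\[
\theta\in H^0(\cX,-mK_\cX+mc_1F)
\]
whose zero divisor on $X$ is $m\Delta$.
Choose also $t\in\cK-\cK^p$ regular outside $b$, and let $c_2$ be its pole order at $b$.
For every $q=p^e$, the elements $1,t,\ldots,t^{q-1}$ form a basis of $\cK$ over $\cK^q$ and lie in $H^0(\cX,qc_2F)$.
Put $c=c_1+c_2+5$ and $\varepsilon=(1-\delta)/(2L^2)$.
The number $\varepsilon\in(0,1/2]$ depends only on $\delta$ and $P$.

Extend $L$ to a Weil divisor $\cL$ on $\cX$.
For integers $n\ge1$ and $a$, set
\[
R(n,a)=H^0(\cX,n\cL+aF)\subset H^0(X,nL),
\]
and define
\[
\beta=\inf\Bigl\{\frac an\Bigm| R(n,a)\ne0\Bigr\},\qquad
\gamma=\inf\Bigl\{\frac an\Bigm| R(n,a)\text{ spans }H^0(X,nL)\text{ over }\cK\Bigr\}.
\]
Intersecting with the square of an ample divisor on $\cX$ shows that $\beta>-\infty$, and $(*)$ shows that $\gamma<\infty$.
Clearly $\beta\le\gamma$.
Choose $0\ne s\in R(n_1,a_1)$ with $a_1/n_1<\beta+1$.
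Choose $(n_2,a_2)$ with $a_2/n_2<\gamma+1$ such that $R(n_2,a_2)$ spans $H^0(X,n_2L)$.

\medskip\noindent
\emph{Step 1: a very ample system of traces.}
For $q=p^e$, write $q-1=mj+r$ with $0\le r<m$, and put $u=\lfloor\varepsilon q/n_1\rfloor$.
Consider the coherent sheaf $\mathcal G=\Fr^e_*\cO_X(-rK_X-un_1L)$ and the $\cO_X$-linear map
\[
\Phi\colon\mathcal G\longrightarrow\cO_X,\qquad w\longmapsto T(\theta^js^uw).
\]
By Lemma~\ref{lem:fedder}, applied to the zero divisors of $\theta^j$ and $s^u$, the map $\Phi$ is surjective.
Let $S_n\subset H^0(X,nL)$ be the image of $H^0(X,\mathcal G(nL))$.

For $i=1,2$, we have
\[
H^i\bigl(X,\mathcal G((3-i)L)\bigr)=H^i\bigl(X,-rK_X+((3-i)q-un_1)L\bigr).
\]
The coefficient of $L$ is at least $q/2$, so these groups vanish for large $q$ by Serre vanishing.
By Castelnuovo--Mumford regularity, $\mathcal G(3L)$ is then globally generated.
Hence $S_3$ has no base points.
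Since $S_4$ contains $H^0(X,L)\cdot S_3$, the system $S_4$ defines a closed immersion.

\medskip\noindent
\emph{Step 2: the poles of the traces.}
Put $\nu=4q-un_1$.
Then $H^0(X,\mathcal G(4L))=H^0(X,-rK_X+\nu L)$, where $\cK$ acts on the right-hand side through $q$-th powers.
For each of the finitely many values of $r$, the module $\bigoplus_{n\ge0}H^0(X,-rK_X+nL)$ is finitely generated over the $\cK$-algebra generated by $R(n_2,a_2)$.
Apply $(*)$ to a finite set of homogeneous generators.
We obtain a constant $c_3$, which may depend on $L$ but not on $q$, such that $H^0(X,-rK_X+\nu L)$ is spanned over $\cK$, for the usual action, by
\[
H^0\bigl(\cX,-rK_\cX+\nu\cL+\lfloor\nu a_2/n_2+c_3\rfloor F\bigr).
\]
The products of these sections with $1,t,\ldots,t^{q-1}$ span it over $\cK^q$.
It follows that $S_4$ is spanned over $\cK$ by traces of sections of $(1-q)K_\cX+4q\cL+a'F$, where
\[
a'=qc_1+ua_1+\lfloor\nu a_2/n_2+c_3\rfloor+qc_2.
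\]
As $q\to\infty$, the ratio $a'/q$ tends to
\[
c_1+c_2+\varepsilon\frac{a_1}{n_1}+(4-\varepsilon)\frac{a_2}{n_2}
<\varepsilon\beta+(4-\varepsilon)\gamma+c-1.
\]
Put $a=\lfloor\varepsilon\beta+(4-\varepsilon)\gamma+c\rfloor$.
Fix $q$ so large that Step~1 applies and $a'\le qa$.
By \eqref{eq:trace}, $S_4$ is spanned by elements of $R(4,a)$.

\medskip\noindent
\emph{Step 3: comparison of the thresholds.}
The image of $X$ under $S_4$ has Hilbert polynomial $P(4t)$.
By the choice of $M$, the products of $M$ elements of $S_4$ span $H^0(X,NL)$.
Thus $R(N,Ma)$ spans $H^0(X,NL)$, and the definition of $\gamma$ gives
\[
4\gamma\le a\le\varepsilon\beta+(4-\varepsilon)\gamma+c.
\]
Hence $\gamma-\beta\le c/\varepsilon$, and
\begin{equation}\label{eq:gap}
a-4\beta\le(4-\varepsilon)(\gamma-\beta)+c\le4c/\varepsilon.
\end{equation}

\medskip\noindent
\emph{Step 4: the Hilbert point.}
Choose a basis of $H^0(X,NL)$ contained in $R(N,Ma)$, and let $x\in\cH(\cK)$ be its Hilbert point.
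The monomials of degree $M'$ in this basis are global sections of the vector bundle
\[
\mathcal E=f_*\cO_\cX(M'N\cL+M'MaF),
\]
whose rank is $\varrho=P(M'N)$.
The Pl\"ucker coordinates of $x$ are the exterior products of $\varrho$ such monomials, so $h(x)\le\deg\mathcal E$.
Put $l=\lfloor4cM'M/\varepsilon\rfloor+1$.
By \eqref{eq:gap}, we have $M'Ma-l<M'N\beta$, and so
\[
H^0(B,\mathcal E(-lb))=R(M'N,M'Ma-l)=0.
\]
Riemann--Roch on $B$ now gives $\deg\mathcal E\le\varrho\,(l+g(B)-1)$.
This bound does not depend on $L$.
\end{proof}

\subsection{Proof of the theorem on polarizations}
We return to the ground field $k$.
We need a form of the Northcott property for finitely generated fields.

\begin{lemma}\label{lem:northcott}
Let $\cK_0\subset k$ be a finitely generated field with transcendence basis $t_1,\ldots,t_n$ over $\F_p$.
Let $\kappa_i$ be the algebraic closure of $\F_p(t_j:j\ne i)$ in $k$, and let $h_i$ be the height on the one-variable function field $\cK_i=\kappa_i\cK_0$ over $\kappa_i$.
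For every $C$, only finitely many $z\in\cK_0$ satisfy $h_i(z)\le C$ for all $i$.
\end{lemma}

\begin{proof}
The function $h_i/[\cK_i:\kappa_i(t_i)]$ extends to the absolute height on $\overline{\cK_0}=\overline{\kappa_i(t_i)}$.
The absolute height of a sum or product is at most the sum of the absolute heights.
It is invariant under automorphisms of $\overline{\cK_0}$ over $\F_p(t_1,\ldots,t_n)$, because they preserve $\kappa_i$ and fix $t_i$.
The minimal polynomial of $z$ over $\F_p(t_1,\ldots,t_n)$ has bounded degree, so its coefficients have bounded absolute height for each $i$.
Written in lowest terms, they therefore have numerators and denominators of bounded degree in each $t_i$.
This leaves finitely many minimal polynomials.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
By (F2), there is $m\ge1$ such that $m\Delta$ is integral and $m(K_X+\Delta)\sim0$.
Choose a finitely generated field $\cK_0\subset k$ over which $X$, the components of $\Delta$, this linear equivalence, and a set of divisors generating $N^1(X)$ are defined.
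We represent each class under consideration by a divisor defined over $\cK_0$.

These divisors all have the same Hilbert polynomial.
By the theorem of Matsusaka--Mumford \cite{MM64}, see also \cite{Kol85}, an ample divisor on a smooth projective surface has a very ample multiple depending only on its Hilbert polynomial, in any characteristic.
Passing to this multiple, we may assume that all our divisors $L$ are very ample with the same Hilbert polynomial $P$.
For each $L$, choose a Hilbert point $x_L\in\cH(\cK_0)$.
If $x_L$ and $x_{L'}$ lie in the same orbit of $G=\operatorname{PGL}_{P(N)}$ over $k$, then an automorphism of $X$ carries the class of $L$ to that of $L'$.
It suffices to show that the points $x_L$ lie in finitely many $G(k)$-orbits.

By Rosenlicht's theorem \cite{Ros63}, an irreducible $G$-variety over $\overline\F_p$ has a dense $G$-stable open subset admitting a geometric quotient.
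By noetherian induction, $\cH_{\overline\F_p}$ is a finite union of $G$-stable locally closed subvarieties $\cH_\alpha$, with invariant morphisms $\varphi_\alpha$ to affine spaces whose nonempty geometric fibers are single orbits.
After a finite extension of $\cK_0$, these data are defined over $\cK_0$.
Fix $\alpha$ and consider the divisors $L$ with $x_L\in\cH_\alpha$.

With the notation of Lemma~\ref{lem:northcott}, apply Proposition~\ref{prop:height} over $\cK_i$.
It gives a point $x_{L,i}\in\cH_\alpha(\cK_i)$ in the orbit of $x_L$, whose height is bounded independently of $L$.
On each member of a finite open cover of $\cH_\alpha$, the coordinates of $\varphi_\alpha$ are ratios of forms with coefficients in $\overline\F_p\subset\kappa_i$.
Hence $h_i$ is bounded on the coordinates of $\varphi_\alpha(x_{L,i})=\varphi_\alpha(x_L)$.
These coordinates lie in $\cK_0$, and the bound holds for every $i$.
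By Lemma~\ref{lem:northcott}, which is trivial if $\cK_0$ is finite, $\varphi_\alpha(x_L)$ takes finitely many values.
\end{proof}

\section{Polyhedral covers on smooth surfaces}\label{sec:covers}

Throughout this section, $(X,\Delta)$ is a klt Calabi--Yau surface pair over $k$ with $X$ smooth.
We write $\Delta=\sum\delta_iD_i$, where the $D_i$ are distinct curves, and we assume that $\delta_i\in\Q\cap(0,1)$.
Let $\Gamma$ be the group of automorphisms of $X$ that preserve every $D_i$, and let $U\subset N^1(X)_\R$ be the span of the $D_i$.

\begin{proposition}\label{prop:cover}
The group $\Gamma$ has a polyhedral cover.
\end{proposition}

The subspace $U$ either contains a class of positive square, or is negative semidefinite and degenerate, or is negative definite.
The last case includes $U=0$.
After some common preparation, we treat the three cases in turn.

\subsection{Extremal curves}
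If $C$ is a curve different from the $D_i$, adjunction gives
\begin{equation}\label{eq:adjunction}
C^2=2p_a(C)-2+\Delta\cdot C\ge-2.
\end{equation}
If $C$ is moreover negative, then $\Delta\cdot C\le1$.

We recall that an extremal ray of $\NE(X)$ that is negative on a curve $C$ is spanned by $C$.
Indeed, every effective class, and by passage to the limit every class in $\NE(X)$, can be written as $aC+z'$ with $a\ge0$, $z'\in\NE(X)$ and $z'\cdot C\ge0$.

\begin{lemma}\label{lem:rays}
There is a set $\mathcal S$ of curves such that the vectors $(C\cdot D_i)_i$, for $C\in\mathcal S$, take finitely many values, and every extremal ray of $\NE(X)$ either lies in $U^\perp$ or is spanned by a member of $\mathcal S$.
\end{lemma}

\begin{proof}
Let $z$ span an extremal ray.
If $z\cdot D_i<0$ for some $i$, then the ray is spanned by $D_i$.
Suppose that $z\cdot D_i\ge0$ for all $i$ and that $z\notin U^\perp$.
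Then $K_X\cdot z=-\Delta\cdot z<0$.
By (F5), the ray is spanned by a curve $C$ with $\Delta\cdot C\le3$, so that $0\le C\cdot D_i\le3/\delta_i$.
We take for $\mathcal S$ these curves together with the $D_i$.
\end{proof}

\begin{lemma}\label{lem:dickson}
Let $\Sigma_0\subset\Nef(X)$ be a rational polyhedral cone.
Then $(\Sigma_0+U)\cap\Nef(X)$ is rational polyhedral.
Consequently, it is a polyhedral cover for $\Gamma$ if $\Amp(X)\subset\Gamma\cdot(\Sigma_0+U)$.
\end{lemma}

\begin{proof}
Let $y_1,\ldots,y_n\in N^1(X)$ generate $\Sigma_0$.
A class $x=\sum s_jy_j+u$, with $s_j\ge0$ and $u\in U$, is nonnegative on $\NE(X)\cap U^\perp$.
By Lemma~\ref{lem:rays}, it is nef if and only if
\[
\sum_js_j\,(y_j\cdot C)+u\cdot C\ge0\qquad\text{for all }C\in\mathcal S.
\]
Divide $\mathcal S$ into finitely many subsets according to the linear form $u\mapsto u\cdot C$ on $U$.
Within each subset, it suffices to impose the inequality when the vector $(y_j\cdot C)_j\in\Z_{\ge0}^n$ is minimal for the product order.
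By Dickson's lemma, there are finitely many minimal vectors.
Thus the pairs $(s,u)$ for which $x$ is nef form a rational polyhedral cone, and so does their image in $N^1(X)_\R$.
\end{proof}

\subsection{The case of a class of positive square}
Suppose that $u^2>0$ for some $u\in U$.
By the Hodge index theorem, $N^1(X)$ has only finitely many classes $z$ for which $|z\cdot u|$ is bounded and $z^2$ is bounded below.
By \eqref{eq:adjunction}, the curves in $\mathcal S$ and the curves in $U^\perp$ therefore have finitely many classes.
A generator of an extremal ray in $U^\perp$ has negative square, so the ray is negative on some curve and is spanned by it.
By Lemma~\ref{lem:rays}, $\NE(X)$ is rational polyhedral.
Hence $\Nef(X)$ itself is a polyhedral cover.

\subsection{The degenerate case}
Suppose that $U$ is negative semidefinite and degenerate.
Write a nonzero rational element of its radical as $A-A'$, where $A$ and $A'$ are effective $\Q$-divisors supported on $\Delta$ without common components.
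In the equality $A^2-2A\cdot A'+A'^2=0$, each term is at most $0$, so $A^2=A'^2=0$.
We may assume that $A\ne0$.
Then $A$ lies in the radical of $U$, and so $A$ is nef.
For small rational $\eta>0$, the pair $(X,\Delta+\eta A)$ is klt.
By (F2), there is a contraction $f\colon X\to B$ onto a smooth curve whose fiber class $F$ is a positive multiple of $A$.
Thus $F\in U$, the $D_i$ are contained in fibers, and the fibers have arithmetic genus one.

Let $V\subset N^1(X)_\R$ be the span of the curves contained in fibers, and put $W=V^\perp$.
Zariski's lemma gives $V\cap W=\R F$.
Consider the affine space
\[
\mathbb A=\{x\in N^1(X)_\R\mid x\cdot F=1\}/\R F.
\]

\begin{lemma}\label{lem:translations}
Some subgroup of $\Gamma$ fixes $F$ and acts on $\mathbb A$ as the group of translations by a full lattice of rational vectors in $W/\R F$.
\end{lemma}

\begin{proof}
Let $Y$ be the generic fiber of $f$ and $\overline Y$ the geometric generic fiber.
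The map $\Pic Y\to\Pic\overline Y$ is injective, and the kernel of $\Pic X\to\Pic Y$ is generated by curves in fibers.
Let $w$ be a divisor whose class lies in $W$.

If $Y$ is not smooth, then $\overline Y$ is a cuspidal rational curve \cite[Chapter~7]{Bad01}, so $\Pic^0\overline Y$ is killed by $p$.
Then $w\in V$.
Thus $W=\R F$, and there is nothing to prove.

Suppose that $Y$ is smooth.
Translation by the degree-zero class $w|_Y$ extends to an automorphism $\tau$ of the relatively minimal model $X_0\to B$.
Let $\Delta_0$ be the pushforward of $\Delta$ to $X_0$.
Since $K_X+\Delta\equiv0$, it is the pullback of $K_{X_0}+\Delta_0$.
Hence $(X_0,\Delta_0)$ is klt, and the curves contracted by $X\to X_0$ have discrepancy at most $0$.
Since $\tau$ preserves each fiber, a power of $\tau$ preserves $\Delta_0$.
By (F4), a further power $\tau^n$ fixes the valuation of every contracted curve.
It induces a birational self-map of $X$ that is an isomorphism in codimension one, and hence an automorphism.
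Enlarging $n$, we may assume that $\tau^n$ preserves every curve contained in a fiber.
In particular, $\tau^n\in\Gamma$.

For a divisor $x$ on $X$, the divisor $\tau^n_*x-x-n(x\cdot F)w$ is linearly trivial on $\overline Y$.
Its class therefore lies in $V$.
It is also orthogonal to $V$, so it lies in $\R F$.
Thus $\tau^n$ acts on $\mathbb A$ as translation by $nw$.
We conclude by letting $w$ run through a basis of $W$.
\end{proof}

Let $\mathcal P\subset\mathbb A$ be the set of classes that are nonnegative on all curves contained in fibers.
It is stable under translation by $W/\R F$.
The quotient is a rational polytope, since the intersection number of such a class with each component of a fiber lies in $[0,1]$.
By Lemma~\ref{lem:translations}, $\mathcal P$ is covered by the translates, under a subgroup of $\Gamma$, of a rational polytope $\mathcal Q\subset\mathcal P$.

Let $y$ be a rational class representing a vertex of $\mathcal Q$.
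After adding a multiple of $F$, we have $y^2>0$ and $y\cdot F=1$, so $y$ is big.
It is then negative on only finitely many curves, none of which lies in a fiber.
After adding a further multiple of $F$, it is nef.
Let $\Sigma_0$ be the cone generated by such nef representatives of the vertices.
Every ample class has a positive multiple whose image lies in $\mathcal P$, so
\[
\Amp(X)\subset\Gamma\cdot(\Sigma_0+\R F)\subset\Gamma\cdot(\Sigma_0+U).
\]
Lemma~\ref{lem:dickson} gives a polyhedral cover.

\subsection{The negative definite case}
Suppose that $U$ is negative definite.
If $A\equiv A'$ are effective $\R$-divisors without common components and $A'$ is supported on $\Delta$, then $A'^2=A\cdot A'\ge0$, and so $A=A'=0$.
This has two consequences.
The classes $D_i$ are linearly independent, and $\Delta$ is the only effective $\R$-divisor numerically equivalent to $-K_X$.
In particular, $\Gamma$ has finite index in $\Aut(X)$.
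We also use the standard fact that $\sum a_iD_i$ is effective if its intersection with every $D_i$ is at most $0$.

\begin{lemma}\label{lem:snc}
The support of $\Delta$ has simple normal crossings.
\end{lemma}

\begin{proof}
Let $Z$ be a nonzero reduced divisor supported on $\Delta$.
Write $Z-\Delta=A-A'$, where $A=\sum_{D_i\subset Z}(1-\delta_i)D_i$ and $A'=\sum_{D_i\not\subset Z}\delta_iD_i$.
Then $(K_X+Z)\cdot A=A^2-A\cdot A'<0$.
Hence some component $D$ of $Z$ satisfies
\[
2p_a(D)-2+(Z-D)\cdot D=(K_X+Z)\cdot D<0.
\]
Thus $D$ is a smooth rational curve and $(Z-D)\cdot D\le1$.
By induction on the number of components, $Z$ has simple normal crossings.
\end{proof}

The lattice $\Lambda=N^1(X)\cap U^\perp$ has signature $(1,n)$ for some $n\ge0$.
Let $\pr\colon N^1(X)_\R\to\Lambda_\R$ be the orthogonal projection, and put
\[
\mathcal A=\Nef(X)\cap\Lambda_\R.
\]
If $x$ is nef, then $\pr(x)-x$ is an effective combination of the $D_i$, and so $\pr(x)$ is nef.
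Since $\pr$ is an open map, it sends $\Amp(X)$ into the interior $\mathcal A^\circ$ of $\mathcal A$ in $\Lambda_\R$.
If $C$ is a curve different from the $D_i$, then $\pr(C)\ne0$.
Otherwise the class $-C$ would be an effective combination of the $D_i$.

\begin{lemma}\label{lem:interior}
For every $d$, the classes $y\in\Lambda\cap\mathcal A^\circ$ with $y^2=d$ form finitely many $\Gamma$-orbits.
\end{lemma}

\begin{proof}
Choose an effective divisor $E$ supported on $\Delta$ with $E\cdot D_i<0$ for every $i$, taking $E=0$ if $\Delta=0$.
Choose $c\ge0$ with $E\le c\Delta$, and an integer $l>c$ with $l^2>-E^2$.
For $y$ as in the statement, put $L=ly-E$.

We claim that $L$ is ample.
We have $L^2>0$ and $L\cdot y>0$, so $L$ is positive on curves of nonnegative square.
It is positive on the $D_i$ by the choice of $E$.
Let $C$ be any other negative curve.
Intersection with $C$ is a nonzero linear form on $\Lambda_\R$ that is nonnegative on $\mathcal A$, so $y\cdot C\ge1$.
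On the other hand, $E\cdot C\le c\,\Delta\cdot C\le c$ by \eqref{eq:adjunction}.
Hence $L\cdot C>0$, and the claim follows from the Nakai--Moishezon criterion.

The numbers $L^2=l^2d+E^2$ and $K_X\cdot L=-K_X\cdot E$ do not depend on $y$.
By Lemma~\ref{lem:snc} and Theorem~\ref{thm:orbits}, the classes $L$ lie in finitely many orbits of $\Aut(X)$, and hence of $\Gamma$.
Since $\Gamma$ fixes $E$, the same holds for the classes $y$.
\end{proof}

Let $\mathcal C\subset\Lambda_\R$ be the component of $\{y^2>0\}$ containing $\mathcal A^\circ$, and let $G$ be the group of isometries of $\Lambda$ preserving $\mathcal C$.
Put
\[
\mathcal R=\{v\in\Lambda^\vee\mid-2\le v^2<0\}.
\]
The next lemma is contained in \cite[Proposition~3.4]{MY15}; we include the short proof.

\begin{lemma}\label{lem:walls}
Let $\Sigma\subset\overline{\mathcal C}$ be a rational polyhedral cone.
Only finitely many hyperplanes $v^\perp$ with $v\in\mathcal R$ meet the interior of $\Sigma$.
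\end{lemma}

\begin{proof}
Fix finitely many generators of $\Sigma$ in $\Lambda$.
If $v^\perp$ meets the interior, there are two generators $x,y$ such that $a=v\cdot x$ and $b=-v\cdot y$ are positive integers.
Put $z=bx+ay$.
Then $v\cdot z=0$ and $z^2\ge2ab>0$.
The projection of $x$ to the negative definite space $z^\perp$ has square $-a^2\mu/z^2$, where $\mu=(x\cdot y)^2-x^2y^2$.
The Cauchy--Schwarz inequality in $z^\perp$ gives $a^2\le2a^2\mu/z^2$, so $ab\le\mu$.
Thus there are finitely many possibilities for $z$.
For each of them, $\mathcal R\cap z^\perp$ is finite.
\end{proof}

We can now finish the proof of Proposition~\ref{prop:cover}.
By reduction theory \cite[Chapter~II, \S4]{AMRT}, there is a rational polyhedral cone $\Sigma\subset\overline{\mathcal C}$, necessarily of full dimension, with $\mathcal C\subset G\cdot\Sigma$.
By Lemma~\ref{lem:walls}, the hyperplanes $v^\perp$ with $v\in\mathcal R$ cut $\Sigma$ into finitely many full-dimensional rational polyhedral cones $\Sigma_1,\ldots,\Sigma_s$.
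Call the cones $g\Sigma_j$, for $g\in G$, \emph{cells}.
As $\mathcal R$ is $G$-stable, no such hyperplane meets the interior of a cell.
The group $\Gamma$ acts on $\Lambda$ through $G$ and permutes the cells.

The cone $\mathcal A$ is defined in $\overline{\mathcal C}$ by the inequalities $y\cdot\pr(C)\ge0$, where $C$ runs through the curves different from the $D_i$.
Each $\pr(C)$ is a nonzero element of $\Lambda^\vee$, and $\pr(C)^2\ge C^2\ge-2$.
So either $\pr(C)\in\mathcal R$, or $\pr(C)^\perp$ does not meet $\mathcal C$.
It follows that a cell whose interior meets $\mathcal A$ is contained in $\mathcal A$.
Therefore the cells contained in $\mathcal A$ cover $\mathcal A^\circ$.

Choose $y_j\in\Lambda$ in the interior of $\Sigma_j$.
If $g\Sigma_j\subset\mathcal A$, then $gy_j\in\Lambda\cap\mathcal A^\circ$ has square $y_j^2$.
By Lemma~\ref{lem:interior}, these classes $gy_j$ lie in finitely many $\Gamma$-orbits.
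The stabilizer of $y_j$ in $G$ is finite, because $y_j^\perp$ is negative definite.
Hence the cells contained in $\mathcal A$ form finitely many $\Gamma$-orbits.
Let $\Sigma_0\subset\mathcal A$ be the sum of a set of representatives.
Then $\mathcal A^\circ\subset\Gamma\cdot\Sigma_0$.
Since $\pr(\Amp(X))\subset\mathcal A^\circ$, we obtain $\Amp(X)\subset\Gamma\cdot(\Sigma_0+U)$, and Lemma~\ref{lem:dickson} gives a polyhedral cover.
This proves Proposition~\ref{prop:cover}. \qed

\section{The cone conjecture}\label{sec:cone}

It remains to descend Proposition~\ref{prop:cover} from the minimal resolution.

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
By Theorem~\ref{thm:looijenga} and Lemma~\ref{lem:plus}, it suffices to find a polyhedral cover for $\Aut(X,\Delta)$.
We shall find one for the subgroup preserving each component of $\Delta$.
This subgroup depends only on the support of $\Delta$, so we may assume that $\Delta$ is a $\Q$-divisor.

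Let $\pi\colon X'\to X$ be the minimal resolution, and write $K_{X'}+\Delta'=\pi^*(K_X+\Delta)$.
Since $K_{X'}$ is nef over $X$, the divisor $\Delta'$ is effective.
Thus $(X',\Delta')$ is a klt Calabi--Yau pair.
Let $\Gamma'$ be the group of automorphisms of $X'$ preserving each component of $\Delta'$.
By Proposition~\ref{prop:cover} and Theorem~\ref{thm:looijenga}, there is a rational polyhedral cone $\Pi'$ with $\Gamma'\cdot\Pi'=\Amp(X')^+$.

Let $\mathcal X_\pi$ be the set of curves contracted by $\pi$.
By (F1), $\pi^*$ identifies $N^1(X)_\R$ with the orthogonal complement of $\mathcal X_\pi$, and $\Nef(X)$ with the set of nef classes in this complement.
Let $\Pi_1,\ldots,\Pi_s$ be the faces of $\Pi'$ whose relative interior has a $\Gamma'$-translate meeting $\pi^*\Amp(X)$.
For each $j$, choose $g_j\in\Gamma'$ giving such a translate.
A curve orthogonal to one point in the relative interior of a convex cone of nef classes is orthogonal to the whole cone.
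Hence $g_j\Pi_j\subset\pi^*\Nef(X)$, and the curves orthogonal to $g_j\Pi_j$ are exactly those in $\mathcal X_\pi$.
Put $\Sigma=\sum_jg_j\Pi_j$, regarded as a rational polyhedral cone in $\Nef(X)$.

Let $x\in\Amp(X)$.
It is a positive combination of rational ample classes, so $\pi^*x\in\Amp(X')^+$.
Thus $\pi^*x$ lies in the relative interior of $g\Pi_j$ for some $g\in\Gamma'$ and some $j$.
The curves orthogonal to $g\Pi_j$ are again exactly those in $\mathcal X_\pi$.
Therefore $gg_j^{-1}$ permutes $\mathcal X_\pi$ and descends to an automorphism $g_0$ of $X$.
It preserves each component of $\Delta$, and $x\in g_{0*}\Sigma$.
So $\Sigma$ is a polyhedral cover.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
For $y\in\Nef^e(X)$, let $Z(y)$ be the set of curves orthogonal to $y$.
This set is constant on the relative interior of each face of the cone $\Pi$ of Theorem~\ref{thm:cone}.
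Hence the sets $Z(y)$ form finitely many $\Aut(X,\Delta)$-orbits.

A contraction is determined, up to an isomorphism of its target, by the set of curves that it contracts.
This set is $Z(y)$, where $y$ is the pullback of an ample class.
If $C$ is a negative curve and $H$ is an ample divisor, then
\[
y=H-\frac{H\cdot C}{C^2}\,C
\]
lies in $\Nef^e(X)$ and $Z(y)=\{C\}$.
This proves the first assertion.
The second follows from Theorem~\ref{thm:looijenga}.
\end{proof}

\begin{remark}[The role of the klt hypothesis]\label{rem:klt}
Theorem~\ref{thm:cone} does not extend to log canonical pairs, as a classical example shows; compare \cite{Tot10}.
Suppose that $k$ is uncountable.
Let $X$ be the blow-up of $\PP^2$ at nine very general points of a smooth cubic, and let $\Delta$ be the strict transform of the cubic.
Then $(X,\Delta)$ is log canonical, $K_X+\Delta\sim0$, the restriction $\Pic X\to\Pic\Delta$ is injective, and $X$ contains infinitely many $(-1)$-curves.

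A subgroup of finite index in $\Aut(X,\Delta)$ acts on $\Delta$ by translations.
It acts trivially on $\Pic^0\Delta$, and hence on the hyperplane $K_X^\perp$.
Since $K_X$ is isotropic, an isometry fixing this hyperplane pointwise is the identity.
So $\Aut(X,\Delta)$ has finite image in $\operatorname{GL}(N^1(X))$, and the conclusions of Theorem~\ref{thm:cone} and Corollary~\ref{cor:finite} fail.
In the proof of Proposition~\ref{prop:height}, a coefficient equal to $1$ would give $\varepsilon=0$, and Step~3 would no longer bound $\gamma-\beta$.
\end{remark}

\end{document}
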